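# CRAMÉR'S ESTIMATE FOR THE EXCLUSION PROCESS IN A RANDOM ENVIRONMENT

Claude

*Autonomous unpublished manuscript*

Lacoin and Yang conjectured that the exclusion process with $N^\beta$ particles on $N$ sites, in an i.i.d. environment with Cramér exponent $\lambda$, mixes in time $N^{\max\{1,1/\lambda,\beta+1/(2\lambda)\}+o(1)}$. We prove this, with an error which is a power of $\log N$. When the third term dominates we find the mixing time to first order. This gives cutoff and, through a Poisson limit theorem for the high excursions of the potential, a Fréchet limit law. We also obtain the limit law of the stationary current between two reservoirs.

*AMS subject classifications.* 60K37, 60K35, 60J27, 60G70.

*Key words and phrases.* Exclusion process, random environment, mixing time, cutoff, high excursions.

**1. Introduction.** In the exclusion process on $[1,N]$ with environment $\omega$, a particle at $x$ jumps to the right at rate $\omega_x$ and to the left at rate $1-\omega_x$. Jumps to occupied sites or out of the segment are suppressed. We take the $\omega_x$ i.i.d. in $[\alpha,1-\alpha]$, where $0<\alpha<1/2$, put $\rho_x=(1-\omega_x)/\omega_x$, and assume
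$$E\log\rho_1<0,\qquad E\rho_1^\lambda=1\quad\text{for some }\lambda\in(0,\infty).$$
Let $t_{N,k}(\varepsilon)$ be the total variation mixing time, given $\omega$, with $k\le N/2$ particles.

Schmid [12] showed that such disorder can make the mixing time superlinear. Lacoin and Yang [11] proved that if $k=N^{\beta+o(1)}$, then with probability tending to one
$$N^{\max\{1,\,1/\lambda,\,\beta+1/(2\lambda)\}+o(1)}\le t_{N,k}(1/4)\le N^{C},$$
where $C$ depends on the law of $\omega$. They conjectured that the lower bound is sharp, and we know of no later improvement of their upper bound. The exponent $1/(2\lambda)$ comes from the physics literature [8, 10, 13], which predicts a stationary current of order $N^{-1/(2\lambda)}$ in models of this kind.

We prove the conjecture and this prediction, and obtain limit laws for the current and, where the current governs it, for the mixing time. The limit laws follow the scheme of Iglehart [6] and Doney and Maller [3], in which an exact Cramér estimate for one excursion leads to a Poisson limit for the high excursions. Here the estimate is applied twice to each excursion, forwards and backwards from the point where it reaches half its height.

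**2. The random walk case.** Define the potential $V$ by $V(0)=0$ and $V(x)-V(x-1)=\log\rho_x$. Its steps are bounded by $b=\log(1/\alpha)$. A single particle has reversible measure $\mu(x)=e^{-V(x)}/\omega_x$, since
$$\mu(x)\omega_x=\mu(x+1)(1-\omega_{x+1})=e^{-V(x)}.\tag{1}$$
An excursion of $V$ above its minimum exceeds height $t$ with probability of exact order $e^{-\lambda t}$; see [3, 6]. The highest excursion in $[1,N]$ therefore delays the particle by a time of order $N^{1/\lambda}$, as in [9].

We need a version of this estimate for the independent sums
$$A_x=e^{-V(x)}\sum_{y\ge x}e^{V(y)},\qquad B_x=e^{V(x)}\sum_{y<x}\frac{\mu(y+1)}{\omega_y}.$$
As in [3], it comes from comparing a variable with a shifted copy. Suppose $\log\rho_1$ is nonarithmetic and $R\ge0$ is independent of $\rho_1$. Goldie's theorem ([5], Theorem 2.3) states that
$$t^\lambda P(R>t)\to\frac1{E\rho_1^\lambda\log\rho_1}\int_0^\infty\{P(R>u)-P(\rho_1R>u)\}u^{\lambda-1}\,du$$
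whenever the integral converges absolutely. The differences $A_0-\rho_1A_1$ and $B_1-\rho_1B_0$ are positive and bounded, and $A_0,B_0$ have all moments of order less than $\lambda$. So the integral is finite and positive in both cases, and
$$P(A_0>t)\sim C_At^{-\lambda},\qquad P(B_0>t)\sim C_Bt^{-\lambda},\qquad 0<C_A,C_B<\infty.\tag{2}$$

Until Section 7 we reset $\omega_x=1-\alpha$ for $x\notin[1,N]$. Put
$$L=\lceil\log^2N\rceil,\quad m=L^4,\quad M=L^8,\quad g=\sqrt{\log N},\quad H_0=\lambda^{-1}\log N-400\log\log N.$$
We regard $[x,y]$ as a *rise* of size $V(y)-V(x)$, or as a *fall* of size $V(x)-V(y)$. A rise is *high* if its size is at least $H_0$, and rises are disjoint if they share no bond. For a suitable $c>0$, the following hold with probability tending to one.

- **(E1)** $V(y)-V(x)\le-c(y-x)$ whenever $y-x\ge L$.
- **(E2)** No rise exceeds $\lambda^{-1}\log N+\log\log N$, and some rise in $[N/8,N/4]$ exceeds $\lambda^{-1}\log N-\log\log N$.
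- **(E3)** A high rise $[x,y]$ contains no fall exceeding $g$, and its *flanks* $[x-10M,x]$ and $[y,y+10M]$ contain no rise exceeding $g$.
- **(E4)** No interval of length $2M$ contains three disjoint rises exceeding $H_0/2$.
- **(E5)** The sum of $e^{V(y)-V(x)}$ over $0\le x<y\le N$ with $y-x<L$ is at most $(NL^2)^{\max(1,1/\lambda)}$.

Indeed, (E1) follows from $E\rho_1^{\lambda/2}<1$, and (E2) from the excursion estimate. A sum of distinct steps of $V$ exceeds $t$ with probability at most $e^{-\lambda t}$. So a failure of (E3) with prescribed endpoints has probability at most $e^{-\lambda(H_0+g)}$ (for an internal fall, omit its steps from the sum). For (E4) the corresponding bound is $e^{-3\lambda H_0/2}$. By (E1) there are only $N(\log N)^{O(1)}$ choices of endpoints. For (E5), apply Markov's inequality to the power $\min(\lambda,1)$ of the sum.

Call $\omega$ *regular* if (E1)–(E5) hold.

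**3. The exclusion process case.** In a regular environment, two high rises within distance $8M$ share a bond. The high rises thus form well separated classes. Choose a largest member $[p,d]$ of each class, breaking ties lexicographically, and call it a *barrier*.

Many particles cross a barrier faster than one does, because they fill it to half its height. To describe this, normalize $V(p)=0$ and put $H=V(d)$. Define
$$p''<p<p'<d'<d<d''$$
as follows. The sites $p''$ and $p'$ are the nearest to $p$, on their respective sides, with $V(p'')\ge0.01H$ and $V(p')\ge0.1H$. The sites $d'$ and $d''$ are the nearest to $d$ with $V(d')\le0.9H$ and $V(d'')\le0.99H$. By (E1), $K=[p'',d'']$ has $O(L)$ sites. The resistances met by a particle at the top and by a hole at the bottom are
$$R^+=\sum_{d'\le x<d''}e^{V(x)},\qquad R^-=\sum_{p''\le x<p'}\frac{\mu(x+1)}{\omega_x}.$$

Let $\nu^z$ be the product measure under which $x$ is occupied with probability $z\mu(x)/(1+z\mu(x))$. Let $W$ be the difference between the numbers of particles in $K$ in two independent samples of $\nu^z$, and put $\Gamma(z)=P(W=0)/P(W=1)$. The current over the barrier will turn out to be
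$$J_p=\frac1{\sqrt{R^+R^-}\;\Gamma(z_*)},\qquad\text{where }z_*=\sqrt{R^+/R^-}.\tag{3}$$
This does not depend on the normalization of $V$.

By Cauchy–Schwarz, a difference of two i.i.d. integer variables has its largest atom at $0$, so $\Gamma\ge1$. Some $x\in K$ has $V(x)=\log z_*+O(1)$. Writing $W=W_1+W_2$, where $W_1$ comes from this site, gives $P(W=1)\ge cP(W_2=0)\ge cP(W=0)$. Together with (E2), this shows that for large $N$
$$1\le\Gamma(z_*)\le C,\qquad ce^{H/2}\le J_p^{-1}\le L^2N^{1/(2\lambda)}.\tag{4}$$

Set
$$T^*=\max_p\frac{\min(p,k,N-p)}{J_p},$$
the maximum being over barriers. The *open process* on an interval is obtained by keeping its first site occupied and its last site empty. Let $\mathcal J_N$ be the stationary current of the open process on $[1,N]$.

THEOREM 1. *There is a constant $C$ such that the following hold for every $\varepsilon\in(0,1)$.*

(i) *Put $\Phi=N+N^{1/\lambda}+kN^{1/(2\lambda)}$. With probability tending to one,*
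$$(\log N)^{-C}\Phi\le t_{N,k}(\varepsilon)\le(\log N)^C\Phi\qquad\text{for all }1\le k\le N/2.$$

(ii) *If $kN^{1/(2\lambda)}\ge(\log N)^C(N+N^{1/\lambda})$, then $t_{N,k}(\varepsilon)/T^*\to1$ in probability. In particular, there is cutoff.*

(iii) *Suppose $\log\rho_1$ is nonarithmetic, and let $\kappa\in(0,\infty)$ be given by* (14). *If $k$ is as in* (ii) *and $k/N\to\theta\in[0,1/2]$, then for $t>0$*
$$P\{t_{N,k}(\varepsilon)\le t\,kN^{1/(2\lambda)}\}\to\exp\Big\{-\kappa\Big(1-\frac{4\lambda\theta}{2\lambda+1}\Big)t^{-2\lambda}\Big\}.$$

(iv) *$\mathcal J_N/\min_pJ_p\to1$ in probability. In the nonarithmetic case, for $u>0$,*
$$P\{N^{1/(2\lambda)}\mathcal J_N>u\}\to\exp(-\kappa u^{2\lambda}).$$

The picture of a half-filled barrier is that of [8, 10, 13], and underlies the lower bound in [11]. Our proof also uses canonical paths with the complementary encoding of [7], and comparisons of height functions in small boxes in the spirit of [2].

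We run all processes with the same Poisson clocks, of rates $\omega_x$ and $1-\omega_{x+1}$ on the bond $(x,x+1)$. This preserves the sitewise order of configurations. Processes are closed unless stated otherwise. By (1), the measures $\nu^z$ are reversible for them, as are their conditionings $\pi$ on the number of particles.

A *height function* of $\eta$ satisfies $h(x)-h(x-1)=\eta_x$. The two clocks at $(x,x+1)$ replace $h(x)$ by
$$\max\{h(x-1),h(x+1)-1\}\quad\text{and}\quad\min\{h(x-1)+1,h(x+1)\},$$
respectively. Hence two height functions which are ordered on an interval stay ordered as long as their boundary values do. For fixed boundary values there is a *top* state, with all particles on the left, and a *bottom* state, with all particles on the right.

Let $Q(t)$ count the particles which have left an open process on an interval $I$. The boundary updates of this process use the lowest possible neighbouring heights. Thus, for any process on an interval containing $I$, open or closed,
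$$\text{net flux over a bond of $I$ in }[0,t]\ \le\ Q(t)+O(|I|).\tag{5}$$
Finally, counting exits from a set $F$ shows that a stationary chain with total jump rate at most $R$ satisfies
$$P(\text{visit }F\text{ in }[0,t])\le(1+Rt)\pi(F).\tag{6}$$

In Sections 4–6 the environment is fixed and regular, and all estimates are uniform over such environments. An event is *overwhelmingly likely* if it fails with probability $O(N^{-j})$ for every $j$. The phrase "from time $s$ on" means "throughout $[s,N^{3+3/\lambda}]$." An overwhelmingly likely statement may be assumed simultaneously for polynomially many intervals, particle numbers and integer starting times.

**4. Short intervals.** Write $\Delta(I)\ge0$ for the largest rise in $I$, and call $\sum V(x)\eta_x$ the energy of $\eta$. For configurations differing at boundedly many sites, energy differences determine the ratios of $\pi$ up to bounded factors.

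Suppose $x<y$, $\eta_x=1$ and $\eta_y=0$, and let $\eta^{xy}$ be the result of exchanging these values. Put $y_0=x$, and let $y_1<\dots<y_r=y$ be the holes in $(x,y]$. Moving the hole at $y_j$ to $y_{j-1}$, for $j=1,\dots,r$ in turn, leads from $\eta$ to $\eta^{xy}$ in $y-x$ jumps. We call this path a *sweep*. Its states differ from $\eta$ at no more than four sites, and their energies relative to $\eta$ have the form
$$V(y_j)-V(x)\quad\text{or}\quad V(y_{j-1})-V(x)+V(y_j)-V(z),\qquad y_{j-1}<z<y_j.$$
In the second case $y_{j-1}$ and $y_j$ are adjacent to particles of $\eta$ in $(x,y)$. So if $V\le v$ at all such particles, the relative energy never exceeds
$$\max\Big\{\max_{[x,y]}V-V(x),\ \ v-V(x)+b+\min\big(\Delta([x,y]),\,v+b-\min_{[x,y]}V\big)\Big\}.\tag{7}$$

LEMMA 2. *On an interval $I$ of $\ell$ sites, with any number of particles, the relaxation time is at most $C\ell^{11}e^{\Delta(I)}$. The same holds with the largest fall in place of $\Delta(I)$.*

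PROOF. Join $\eta$ to $\xi$ by moving the $r$ particles of $\eta\setminus\xi$ one at a time to the sites of $\xi\setminus\eta$, taking both sets in independent uniform orders. Give this random path weight $\pi(\eta)\pi(\xi)$. After $j$ moves its state $\zeta$ is uniform among $\binom rj^2$ possibilities.

With $\zeta'=\eta+\xi-\zeta$ we have $\pi(\eta)\pi(\xi)=\pi(\zeta)\pi(\zeta')$, and each $(\zeta,\zeta',j)$ arises from $\binom rj^2$ pairs $(\eta,\xi)$. The total weight through $\zeta$ is therefore at most $\ell\pi(\zeta)$. By Cauchy–Schwarz,
$$\operatorname{Var}_\pi f\le\ell^2\sum_{\eta}\ \sum_{x<y:\ \eta_x=1,\ \eta_y=0}\min\{\pi(\eta),\pi(\eta^{xy})\}\,\{f(\eta^{xy})-f(\eta)\}^2.$$

Given $\eta,x,y$, let $z$ maximize $V$ among the particles in $[x,y)$. Sweep from $z$ to $y$, and then, if $z\ne x$, from $x$ to $z$. By (7) with $v=V(z)$, the energy never exceeds the larger of its initial and final values by more than $\Delta(I)+b$. The path has at most $\ell$ jumps, each of rate at least $\alpha$. Its states differ from $\eta$ at no more than six sites, so each transition is used by $O(\ell^8)$ triples. A second use of Cauchy–Schwarz proves the first claim, and reflection gives the second. □

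Call a height function *settled* if it exceeds the bottom state by at most $L$, and equals it at distance $L$ or more from the bottom state's corner.

LEMMA 3. *Let $|I|\le2M$ and $a(I)=\lceil M^{14}e^{\Delta(I)}\rceil$. The following are overwhelmingly likely, simultaneously for all initial states.*

(a) *From time $a(I)$ on, all processes on $I$ with the same number of particles coincide and are settled.*

(b) *For each $x$, $h_t(x)\le h_0(x)+L$ from time $0$ on.*

PROOF. A state which is not settled has a particle at some $x$ and a hole at some $y\ge x+L$. By (E1), exchanging them increases $\pi$ by a factor at least $ce^{cL}$. So by (6) a stationary process is overwhelmingly likely to remain settled.

Since $\min\pi\ge e^{-CM^2}$, Lemma 2 shows that at time $a(I)$ the top and bottom processes are within $e^{-cM^3}$ of $\pi$. The expected area between them is then $O(M^2e^{-cM^3})$, which proves (a).

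For (b), $h_0$ lies below $y\mapsto h_0(x)+(y-x)_+$. This is the bottom state for its own boundary values, so it lies below a stationary process. □

The *box at $x$* is the process on $(x-M,x+M]$ with boundary heights $0$ and $M$. Its bottom state has $h(x)=0$. Say that the box *drains in time $t$* if it is overwhelmingly likely that, for all initial states, $h(x)\le m$ from time $t$ on. Draining can be much faster than settling.

LEMMA 4. *A box containing no high rise drains in time $N^{1/(2\lambda)}$.*

PROOF. Put $D=3\log M$. Let $t$ range over the multiples of $D$ with
$$V(x+M)\le t<V(x-M+1)-H_0/2.$$
Let $y(t)$ be the first site with $V\le t$ after the last site of the box with $V>t+H_0/2$. Then $t-b<V(y(t))\le t$. Within the box, $V\le t+H_0/2$ to the right of $y(t)$. Since there is no high rise, $V\ge t-H_0/2$ to its left. Call these sites *checkpoints*. They move strictly to the right as $t$ decreases. By (E1), the gaps between them, and those at the two ends of the box, are shorter than $L$.

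A particle at $z$ and a hole at $y>z$ form a *good pair* if either

- $z$ and $y$ are consecutive checkpoints, or
- $L\le y-z\le2L$ and $\Delta([z,y])\le H_0/2$.

Given a good pair, let $z'$ be the last particle in $[z,y)$ with $V(z')\ge V(z)$, and sweep from $z'$ to $y$. The result $\eta'$ satisfies $\pi(\eta)\le Ce^{-D}\pi(\eta')$. By (7) with $v=V(z)$, the relative energy along the sweep is at most $H_0/2+D+2b$.

Let $F$ be the set of states with no good pair, and choose one such sweep for each $\eta\notin F$. If $f$ vanishes on $F$, then
$$\begin{aligned}\pi(f^2)&\le2\sum_{\eta\notin F}\pi(\eta)\{f(\eta)-f(\eta')\}^2+2\sum_{\eta\notin F}\pi(\eta)f(\eta')^2\\&\le CM^8e^{H_0/2}\mathcal E(f,f)+CM^{-1}\pi(f^2),\end{aligned}$$
where $\mathcal E$ is the Dirichlet form. Here we used that each transition lies on $O(M^4)$ sweeps, and that each $\eta'$ has $O(M^2)$ preimages. The chain killed on $F$ thus has principal eigenvalue at least $cM^{-8}e^{-H_0/2}$. As $\min\pi\ge e^{-CM^2}$, the top process is overwhelmingly likely to hit $F$ by time $M^{11}e^{H_0/2}\le N^{1/(2\lambda)}$.

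For $\eta\in F$ the checkpoints read $0\cdots01\cdots1$. So either all those up to $x$ are empty, or all those beyond $x$ are occupied. In the first case, a particle at $z\le x-2L$ has an empty checkpoint in $[z+L,z+2L]$, so $[z,z+2L]$ must contain a rise exceeding $H_0/2$. By (E1) and (E4) there are $O(L)$ such $z$, whence $h(x)=O(L)$. In the second case the same argument bounds the number of holes beyond $x$, which also equals $h(x)$. Now apply Lemma 3(b) at the hitting time. □

**5. The current over a barrier.** Fix a barrier, normalize $V(p)=0$, and put $J=J_p$ and $t_0=\lceil L^2/J\rceil$. Write $X\lesssim Y$ for $X\le e^{o(H)}Y$, so that $M\lesssim1$ and $t_0\lesssim e^{H/2}$. By (E3), up to errors $o(H)$, the potential increases on $[p,d]$ and decreases on both flanks.

LEMMA 5. (a) *For the open process on $K$, from any initial state, $Q(t_0)/L^2\to1$ in mean square.*

(b) *For the process on $(p-L^3,p+L^3]$ with $L^3$ particles, started from the top, $\{h_0(p)-h_{t_0}(p)\}/L^2\to1$ in probability.*

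PROOF. *Step 1: a birth and death chain.* Let $Z_n$ be the $n$th elementary symmetric function of $(\mu(x))_{x\in K}$, and let $\pi_n$ be the equilibrium on $K$ with $n$ particles. By Newton's inequalities, $z_n=Z_{n-1}/Z_n$ increases with $n$. For $0\le n\le|K|$ put
$$\gamma_n^+=\frac{z_n}{R^+},\qquad\gamma_n^-=\frac1{z_{n+1}R^-},$$
with $\gamma_0^+=\gamma_{|K|}^-=0$. The probability vector $\varpi_n\propto Z_n^2z_*^{2n}$ satisfies $\varpi_n\gamma_n^-=\varpi_{n+1}\gamma_{n+1}^+$, and (3) says that $\sum\varpi_n\gamma_n^\pm=J$. Define $\delta_1,\dots,\delta_{|K|}$ by either of the equivalent equations
$$\varpi_n\gamma_n^-\delta_{n+1}=\sum_{j\le n}\varpi_j(J-\gamma_j^+),\qquad\varpi_n\gamma_n^-(1-\delta_{n+1})=\sum_{j\le n}\varpi_j(\gamma_j^--J).$$
Both sums are nonnegative, since $\gamma^+$ increases and $\gamma^-$ decreases. Hence $0\le\delta_n\le1$, and differencing gives
$$(1-\delta_n)\gamma_n^++\delta_{n+1}\gamma_n^-=J.\tag{8}$$

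*Step 2: preliminary bounds.* The open process follows the closed dynamics on $K$, except that a particle reaching $d''$ is deleted and a hole reaching $p''$ is filled. Call these events right and left *passages*. Put $K^+=[d',d'']$ and $K^-=[p'',p']$. A state is *clean* if it has no particle in $K^+$ and no hole in $K^-$.

Let $\eta^-\le\eta^+$ be stationary closed processes on $K$ with laws $\nu^z$, for $z=e^{0.45H}$ and $z=e^{0.55H}$. By (6), outside an event of probability $\lesssim e^{-0.04H}$, the following hold throughout $[0,t_0]$:

- $\eta^+$ occupies $p''$ and has at most one particle in $K^+$;
- $\eta^-$ leaves $d''$ empty and has at most one hole in $K^-$.

By (5) we may choose the initial state of the open process $\eta$. Take it to be $\eta_0^-$, with the end sites corrected if necessary. With probability $1-o(1)$ this state is clean, and $\eta^-\le\eta\le\eta^+$ throughout $[0,t_0]$.

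Under $\nu^z$ the particle number $n$ satisfies $Ez_n\le z$ and $Ez_{n+1}^{-1}\le z^{-1}$. So we may also assume that the particle number of $\eta$ always satisfies
$$z_n\le Le^{0.55H},\qquad z_{n+1}^{-1}\le Le^{-0.45H}.\tag{9}$$

Now start the closed dynamics on $K$ from any clean state, and put $t_1=e^{0.02H}$. A sample of $\nu^z$ with $z=e^{0.95H}$ dominates this state except with probability $\lesssim e^{-0.05H}$. Apply (6) to the stationary process started from that sample, and argue symmetrically for holes. Except with probability $\lesssim e^{-0.02H}$, no particle visits $[d,d'']$ and no hole visits $[p'',p]$ before time $t_1$. We call this a *quiet period*.

The largest fall in $K$ is $0.01H+o(H)$. By Lemma 2, the law at time $t_1$ has density at most $2$ with respect to $\pi_n$. An exchange shows that having both a particle in $K^+$ and a hole in $K^-$ has $\pi_n$-probability $\lesssim e^{-0.8H}$. This therefore occurs during $[t_1,t_0]$ with probability $\lesssim e^{-0.3H}$.

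Apply these estimates after successive passages. With probability $1-o(1)$, each of the first $3L^2$ passages which occurs before $t_0$ leaves a clean state and is followed by a quiet period.

*Step 3: a martingale.* Put
$$G^+=\sum_{x\in K^+}\frac{\eta_x}{R^+}\sum_{d'\le y<x}e^{V(y)},\qquad G^-=\sum_{x\in K^-}\frac{1-\eta_x}{R^-}\sum_{x\le y<p'}\frac{\mu(y+1)}{\omega_y}.$$
Let $\mathcal L$ be the closed generator on $K$. Suppose $\eta_{p''}=1$, $\eta_{d''}=0$, and there is at most one particle in $K^+$ and at most one hole in $K^-$. By (1) the sums $\mathcal LG^\pm$ then telescope to
$$f^+=\frac{\eta_{d'}}{\mu(d')R^+},\qquad f^-=\frac{\mu(p')(1-\eta_{p'})}{R^-}.$$
We have $\pi_n(f^+)=\gamma_n^+\pi_{n-1}(\eta_{d'}=0)$ and $\pi_n(f^-)=\gamma_n^-\pi_{n+1}(\eta_{p'}=1)$. Also
$$\pi_{n-1}(\eta_{d'}=1)\le\mu(d')z_n,\qquad\pi_{n+1}(\eta_{p'}=0)\le\{\mu(p')z_{n+1}\}^{-1}.$$
Hence (9) gives $|\pi_n(f^\pm)-\gamma_n^\pm|\lesssim e^{-0.8H}$.

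Since $\|f^\pm\|_\infty\lesssim e^{-0.1H}$, Lemma 2 shows that
$$\chi_n^\pm=\int_0^\infty\{e^{t\mathcal L}f^\pm-\pi_n(f^\pm)\}\,dt$$
satisfies $\|\chi_n^\pm\|_\infty\lesssim e^{-0.09H}$. By (8), on the states just described,
$$\Psi_n=(1-\delta_n)(G^++\chi_n^+)+\delta_{n+1}(G^-+\chi_n^-)\quad\text{satisfies}\quad\mathcal L\Psi_n=(1+o(1))J.\tag{10}$$

Let $\tau$ be the earliest of $t_0$, the time of passage number $3L^2$, and the first failure of a property from Step 2. Cut $[0,\tau]$ at the passages. On the $j$th piece, let $Y_j$ be the increment of $\Psi_n$, taken before any final deletion or filling, minus the integral of $\mathcal L\Psi_n$. These are martingale differences.

As $\Psi_n$ is bounded up to $\tau$, (10) shows that the expected remaining length of a piece is always $O(1/J)$. Its second moment is therefore $O(1/J^2)$. Thus $EY_j^2=O(1)$, and $\sum Y_j=O(L)$ in probability.

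In the absence of a failure, $\Psi_n$ increases by $1-\delta_n+o(1)$ over a piece ending in a right passage, and by $\delta_{n+1}+o(1)$ over one ending in a left passage. Up to $o(1)$, these are the increments of $Q+\delta_1+\dots+\delta_n$, which differs from $Q$ by $O(L)$. Hence
$$Q(\tau)=J\tau+o(L^2)\qquad\text{in probability}.$$
After $3L^2$ passages we would have $Q\ge3L^2/2-O(L)$. So $\tau=t_0$ with probability $1-o(1)$, and (a) holds in probability, uniformly in the initial state. Restarting whenever $Q$ increases by $2L^2$ gives $P\{Q(t_0)\ge2jL^2\}\le2^{-j}$, which completes (a).

*Step 4: the closed process.* Start the process in (b) with $\eta_0$ on $K$, all sites to the left occupied, and all sites to the right empty. This alters its heights by $O(L)$ at all times.

Let $\xi$ be a closed process on $(d,p+L^3]$, initially empty, to which a particle is added at $d''$ at each right passage. Put $t_2=\lceil e^{0.001H}\rceil$. Suppose all particles of $\xi$ lie at or beyond $d''$ just after an addition. Domination by $\nu^z$ with $z=e^{0.995H}$ shows that, except with probability $\lesssim e^{-0.004H}$, none visits $d+1$ during the next $t_2$ units of time. After that, by Lemma 3(a), $\xi$ is settled until the next addition. Having at most $3L^2$ particles, it then avoids $(d,d''+1]$.

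The quiet periods are longer than $t_2$. By induction, with probability $1-o(1)$ the particles of $\xi$ never visit $d+1$ and are never adjacent to those of $\eta$ before $t_0$. The same holds for the holes expelled on the left. On this event the three processes together form exactly the closed process. Its flux is $Q(t_0)+O(L)$, which proves (b). □

LEMMA 6. *If the box at $x$ contains a high rise from the class of $[p,d]$, it drains in time*
$$(1+o(1))\{(M-|p-x|)_++m\}/J_p.$$

PROOF. Note that $|p-x|\le M+L$. Suppose first that $p$ is in the box. Assume that $h(p)\le u$ from some integer time on, where $u$ is at most the top height at $p$ and $u>(p-x)_++3L^3$.

Apply Lemma 3(a) on $(x-M,p]$ with boundary heights $0,u$, and on $(d,x+M]$ with boundary heights $\min(u+L,M),M$. These intervals lie in the flanks. So after a further time $t_2$, and from then on,
$$h(p-L^3)\le u-L^3,\qquad h(p+L^3)\le u+L.$$
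We may now compare $h$ with the process of Lemma 5(b), placed with its peak at height $u+L$, and run it for time $t_0$. With probability $1-o(1)$ its peak falls by $(1-o(1))L^2$. By Lemma 3(b), our bound $u$ then improves by $(1-o(1))L^2$. Otherwise we keep the old bound.

Each such trial takes time $(1+o(1))L^2/J$, and successive trials use independent clocks. Initially the top and bottom heights at $p$ differ by $M-|p-x|$. Take $(1+o(1))(M-|p-x|+m)/L^2$ trials, a number at least $L^2$. By Hoeffding's inequality, it is overwhelmingly likely that these bring the bound to $(p-x)_++3L^3$ or below.

From then on, $h$ is within $3L^3+L$ of the bottom at all points of the box within distance $L$ of $p$. If $p$ is outside the box, this is true from the start. If $x$ is such a point, we are done. Otherwise let $y$ be whichever of $p\pm L$ is nearer to $x$. The interval from $y$, through $x$, to the end of the box lies in a flank. By Lemma 3(a), $h(x)\le3L^3+2L\le m$ after a further time $t_2$. □

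**6. The whole segment.** We now combine the boxes so that the settling time of each is paid only a bounded number of times. Take an interval containing $[1,N]$ with $n\le3N^{1+1/\lambda}$ sites, relabelled as $(0,n]$. Put $k\le n/2$ particles on it, and let $w(y)=\min(y,k,n-y)$.

PROPOSITION 7. *It is overwhelmingly likely that the processes from all initial states coincide, and agree with the bottom state outside $(n-k-M,n-k+M]$, by time*
$$(1+o(1))\max_p\frac{w(p)}{J_p}+O(kN^{1/(2\lambda)}L^{-2})+(\log N)^C(n+N^{1/\lambda}).\tag{11}$$

PROOF. Let $h$ be the top process, extended by $0$ on the left and by $k$ on the right. For $x$ in the grid $n-k+M\mathbb Z$, let $a_x=a((x-M,x+M])$. Let $c_x$ be the smaller of $a_x$ and the draining time from Lemma 4 or 6, rounded up. The box at $x$ drains in time $c_x$.

Let $S(x,u)$ be the least integer time from which on $h(x)\le u$. Put $v=u-x+n-k$, and consider pairs $(x,u)$ with $u,v\ge0$ and $u+v\ge M$. Call a pair *terminal* if $u\ge k$ or $v\ge n-k$; then $S(x,u)=0$. For any other pair,
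$$S(x,u)\le\max\{S(x-M,u_-),S(x+M,u_+)\}+\text{cost}\tag{12}$$
under each of the following rules.

| Rule | Condition | $u_-$ | $u_+$ | Cost |
|---|---|---|---|---|
| I | $v\ge m$ | $u$ | $u+M-m$ | $a_x$ |
| II | $u\ge m$ | $u-m$ | $u+M$ | $a_x$ |
| III | $u,v\ge m$ | $u-m$ | $u+M-m$ | $c_x$ |

To see this, compare $h$ with the process on $(x-M,x+M]$ with boundary heights $u_\pm$, started from the top at the time given by the maximum in (12). Its heights are at least $(y-n+k)_+$, so it also dominates $h$ at any points $y\le0$ or $y\ge n$. Rules I and II now follow from Lemma 3(a), and Rule III from draining.

Start at $(n-k-M,0)$ or $(n-k+M,M)$. Repeatedly move to a pair attaining the maximum in (12), until a terminal pair is reached. At the first visit to a grid point use Rule I if $v\ge m$, and Rule II otherwise. At every return use Rule III.

A right step adds $(M,0)$ to $(u,v)$ and a left step adds $(0,M)$, in each case with a possible loss of $(m,m)$. Thus $u+v$ increases by at least $M-2m$ per step, and the path ends. Since $u-v$ depends only on $x$, we have $u,v\ge m$ at each return, as Rule III requires.

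Let $r_e$ and $l_e$ count the right and left crossings of the grid edge $e$, with totals $r$ and $l$. A return to $x$ completes an excursion using one crossing in each direction of an edge at $x$. Hence there are at most $2r$ returns, and their total cost is at most
$$\sum_e\min(r_e,l_e)\,c_e,\qquad\text{where }c_e=c_x+c_{x+M}\text{ for }e=(x,x+M).$$

Rule II is used only at the start or just after a right step, and a left step under Rule I has no loss. So there are at most $4r+1$ losses. At the end $u\le k+M$ and $v\le n-k+M$, whence
$$rM\le k+O(M+km/M),\qquad lM\le n-k+O(M+km/M).$$

Put $\Sigma=\sum_e(\min(r_e,l_e)-1)_+$. This is at most $r$ minus the number of edges crossed rightwards, and at most $l$ minus the number crossed leftwards. The path starts within $M$ of $n-k$, so for every visited point $y$,
$$M\Sigma\le w(y)+O(M+km/M).$$
Take $y$ on the most expensive edge $e$ that is crossed. The total cost of the path is then at most
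$$3\sum_xa_x+\{w(y)+O(M+km/M)\}\,c_e/M.\tag{13}$$

If neither box of $e$ contains a high rise, then $c_e=O(N^{1/(2\lambda)})$. Otherwise a single barrier is involved, with $|p-y|\le3M$. Since
$$(M-|p-x|)_++(M-|p-x-M|)_+\le M,$$
Lemmas 4 and 6 give $c_e\le(1+o(1))M/J_p+O(N^{1/(2\lambda)})$. By (4) and (E5), the quantity (13) is bounded by (11).

From this time on, every process agrees with the bottom state outside $(n-k-M,\min(n-k+M,n)]$. Lemma 3(a) on that interval completes the proof. □

PROOF OF THEOREM 1(i) AND (ii). The upper bounds follow from Proposition 7 with $n=N$, together with (4). For the lower bounds we start from the top, and use that $\pi$ is concentrated on settled states, as in Lemma 3.

The leftmost particle must reach $N/2-L$. It stays to the left of a single particle driven by the same clocks. That particle jumps at rate at most one, so $t_{N,k}(\varepsilon)\ge N/4$. It must also cross the barrier $[p,d]$ supplied by (E2). Started at $p$, its law is always bounded by $\mu(\cdot)/\mu(p)$. As in (6), it reaches $d$ within time $t$ with probability at most $C(1+t)e^{-H}$. Thus $t_{N,k}(\varepsilon)\ge N^{1/\lambda}/L$.

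Next take any barrier with $w(p)\ge M$. The net flux at $p$ must reach $w(p)-L$. By (5), the flux up to time $t$ is bounded by a sum of $\lceil t/t_0\rceil$ independent copies of $Q(t_0)+O(L)$. Lemma 5(a) and Chebyshev's inequality give $t_{N,k}(\varepsilon)\ge(1-o(1))w(p)/J_p$. Using (4) for the remaining barriers,
$$t_{N,k}(\varepsilon)\ge(1-o(1))T^*-ML^2N^{1/(2\lambda)}.$$

Finally, (E2) and (4) give $T^*\ge ckN^{1/(2\lambda)}/\sqrt{\log N}$. This proves (i). It also shows that, under the hypothesis of (ii) with $C$ large, all the error terms are $o(T^*)$. □

**7. The Poisson limit.** Let $\omega$ again be i.i.d. on $\mathbb Z$, with $\log\rho_1$ nonarithmetic. With probability tending to one this leaves the barriers in $[1,N]$ unchanged, as none lies within $30M$ of an end.

Let $\widetilde P$ be the i.i.d. law obtained by tilting each $\omega_x$ by $\rho_x^\lambda$. Under $\widetilde P$ the potential has positive drift, say $2c_0$. The difference $W$ of Section 3, summed site by site over all of $\mathbb Z$, then has finitely many nonzero terms. So it defines a ratio $\Gamma_\infty(z)$. With $U=\sup_{y<0}V(y)$, set
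$$\kappa=\lambda C_AC_B\,\widetilde E\Big[\int_U^0\Gamma_\infty(e^u)^{2\lambda}\,du;\ U<0\Big].\tag{14}$$
We have $U\ge-b$ and $\widetilde P(U<0)>0$, and the integrand is bounded above and below as in (4). Thus $0<\kappa<\infty$. A product of two tail constants arises in a related way for a single particle in [4].

LEMMA 8. *The points $(p/N,N^{-1/(2\lambda)}/J_p)$ converge to a Poisson process on $[0,1]\times(0,\infty]$, whose intensity gives mass $\kappa|I|t^{-2\lambda}$ to $I\times(t,\infty]$.*

PROOF. Write $t_N=N^{1/(2\lambda)}$. Call $x$ an *anchor* if (E1) and (E3) hold on $[x-20M,x+20M]$, and $x$ is the first site of a barrier at which $V\ge\log z_*$. By Section 2, these local conditions fail with probability $o(1/N)$. When they hold, the height of a barrier near $x$ is at most $H_0+g+b$, by (E3).

Suppose $0$ lies on a barrier and $V(0)-V(p)=H/2+o(H)$. The terms of $A_0$ and $B_0$ outside the sums $R^+$ and $R^-$ are then negligible. More precisely, in the normalization $V(0)=0$, and outside an event of probability $o(1/N)$,
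$$A_0=(1+o(1))R^+,\qquad B_0=(1+o(1))R^-.\tag{15}$$
In particular, if $0$ is an anchor with $J_p^{-1}>tt_N$, then $A_0/B_0$ is bounded above and below. By (3) and the bound on $\Gamma$, it follows that $A_0,B_0>\delta t_N$ for some $\delta=\delta(t)>0$.

Conversely, suppose $A_0,B_0>\delta t_N$. Outside an event of probability $o(1/N)$, there are rises of size at least $\log t_N-\log L-O(1)$ ending and starting at $0$. Together they form a high rise, with $0$ at half height up to $o(H)$. So (15) applies again.

For fixed $r$,
$$A_0=e^{V(r)}A_r+O(1),\qquad B_0=e^{-V(-r)}B_{-r}+O(1),$$
and $A_r$, $B_{-r}$ and $(\omega_y)_{-r<y\le r}$ are independent. By (2), on $\{a_1,a_2>\delta\}$ we therefore have the weak convergence
$$NP\{A_0/t_N\in da_1,\ B_0/t_N\in da_2,\ d\omega\}\to\lambda^2C_AC_B(a_1a_2)^{-\lambda-1}\,da_1\,da_2\,\widetilde P(d\omega).\tag{16}$$

We must check that distant sites of $K$ do not matter. For $0<j\le d'$ we have $e^{V(j)}A_j\ge R^+>\delta t_N/2$. By (2) and independence,
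$$P\{B_0>\delta t_N,\ e^{V(j)}A_j>\delta t_N/2,\ V(j)\le c_0j\}\le CN^{-1}\widetilde P\{V(j)\le c_0j\}.$$
The last probability is exponentially small in $j$. The same argument applies to the sites $-j\ge p'$, and the sites of $K$ outside $[p',d']$ have $|V|\ge H/3$.

Thus, outside an event of probability $(Ce^{-cr}+o(1))/N$, the sum of $e^{-|V(y)|}$ over $y\in K$ with $|y|>r$ is at most $Ce^{-c_0r}+o(1)$. Moreover $V(y)<-c_0r$ at those with $y<-r$. For large $r$, these sites do not affect the anchor condition, and they change the law of $W$ by at most $Ce^{-c_0r}+o(1)$ in total variation.

We can therefore use (16) and then let $r\to\infty$. The boundaries of the events concerned are null, because $(a_1,a_2)$ has a density. Write $a_1=se^u$ and $a_2=se^{-u}$. In the limit, $0$ is an anchor when $U<u\le0$, and $J_p^{-1}/t_N$ becomes $s\Gamma_\infty(e^u)$. Since $da_1\,da_2=2s\,ds\,du$, integration over $s$ yields
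$$NP\{0\text{ is an anchor},\ J_p^{-1}>tt_N\}\to\kappa t^{-2\lambda}.$$

The marked anchors have dependence range $O(M)$. Two given sites can both be anchors only if there are disjoint high rises near them, which has probability at most $N^{-2+o(1)}$. The Chen–Stein bound ([1], Theorem 1) controls the distance of an anchor count from the Poisson law by the sums, over dependent pairs, of the products of their probabilities and of their joint probabilities. Here these sums are at most $N^{-1+o(1)}$. The count in any finite union of rectangles thus has the required Poisson limit, and its mean converges. This proves the lemma. □

PROOF OF THEOREM 1(iii) AND (iv). Part (iii) follows from (ii) and Lemma 8, since for $\theta>0$
$$\int_0^1\{\min(y,\theta,1-y)/\theta\}^{2\lambda}\,dy=1-\frac{4\lambda\theta}{2\lambda+1},$$
while for $\theta=0$ we have $w(yN)/k\to1$ on $(0,1)$.

For (iv), return to the regular environment of Section 2. Taking expectations in (5) and using Lemma 5(a) gives $\mathcal J_N\le(1+o(1))\min J_p$.

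For the reverse bound, apply Proposition 7 with $k=\lceil N^{1+1/\lambda}\rceil$ and $n=2k$, placing $[1,N]$ in the middle. It is overwhelmingly likely that the net flux over the central bond is at least $k-M$ at a time $t=(1+o(1))k/\min J_p$. By (5), the stationary open process on $[1,N]$ then has $Q(t)\ge k-O(N)$. Hence $t\mathcal J_N\ge(1-o(1))k$. This proves the first assertion, and Lemma 8 gives the second. □

REMARK 9. The conjecture in [11] also covers $\lambda=\infty$, meaning $\rho_1\le1$ almost surely, a case studied in [12]. Then $\Delta(I)=0$ for all $I$ and (E1) still holds. Taking $c_x=a_x$ in (13) gives $N/4\le t_{N,k}(\varepsilon)\le N(\log N)^C$, as conjectured. Outside the range of Theorem 1(ii) we have not determined the logarithmic factors.
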